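\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\Src{\mathcal S}
\def\Rec{\mathcal R}
\def\G{\mathcal G}
\def\H{\mathcal H}
\def\bar{\overline}
\def\tilde{\widetilde}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Disjoint data in open media]{Inverse problem for the wave equation in an open medium with sources and receivers on arbitrary disjoint sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of recovering a medium from waves that are generated in one small open set $\Src$ and observed in another, $\Rec$. On compact manifolds uniqueness is known under lower bounds for eigenfunctions, and it fails in general. We prove two uniqueness theorems, with no controllability, spectral or genericity assumption, for media from which waves can escape to infinity. First, every orientable Riemannian surface with one Euclidean end is determined up to isometry by the data on any $\Src$ and $\Rec$. Second, in every dimension $n \ge 2$, a wave speed in a half-space that is constant outside a compact set is determined by Dirichlet data on any $\Src$ and Neumann data on any $\Rec$. For the Schr\"odinger equation in the half-space a single positive frequency suffices.
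\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, connected and complete Riemannian manifold. If $M$ has no boundary, we consider the wave equation
\begin{align}
\label{eq_wave}
(\p_t^2 - \Delta_g) u = f \quad \text{in $(0,\infty) \times M$}, \qquad u|_{t=0} = \p_t u|_{t=0} = 0,
\end{align}
and define for open and nonempty $\Src, \Rec \subset M$ the source-to-solution operator
\begin{align*}
L_{M,g,\Src,\Rec} : f \mapsto u|_{(0,\infty) \times \Rec}, \quad f \in C_0^\infty((0,\infty) \times \Src).
\end{align*}
If $\Src$ and $\Rec$ are instead open subsets of $\p M$, we solve the homogeneous equation with Dirichlet data $f$ and define the restricted Dirichlet-to-Neumann operator
\begin{align*}
\Lambda_{M,g,\Src,\Rec} : f \mapsto \p_\nu u|_{(0,\infty) \times \Rec}, \quad f \in C_0^\infty((0,\infty) \times \Src).
\end{align*}
The disjoint data problem asks if these operators determine $(M,g)$ when $\bar \Src \cap \bar \Rec = \emptyset$. A basic motivation is seismic exploration, where recordings cannot be made next to the sources.

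Lassas and Oksanen \cite{LO14} gave a positive answer for compact manifolds that are exactly controllable from $\Src$ or, more generally, whose eigenfunctions satisfy the Hassell--Tao lower bound on $\Src$. Such hypotheses concern the unknown medium, and they can fail for small sets even in a Euclidean ball. Ylinen \cite{Y} has recently shown that on closed manifolds hypotheses of this type cannot be dropped: in every dimension $n \ge 2$ there are non-isometric closed manifolds with the same data.

In seismic exploration, however, the medium is usually modelled as unbounded, and waves radiate out of the region of interest. We show that this can restore uniqueness, even though nothing is measured far away and both $\Src$ and $\Rec$ lie in the unknown region.

We say that a Riemannian surface $(M,g)$ without boundary has {\em one Euclidean end} if it is obtained by gluing $\{w \in \C;\ |w| \ge r_0\}$, with its Euclidean metric, to a compact surface $M_0$ bounded by a circle. Our first main result is the following.

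\begin{theorem}
\label{thm_surface}
Let $(M_j,g_j)$, $j=1,2$, be smooth, connected and orientable Riemannian surfaces with one Euclidean end, and let $\Src_j, \Rec_j \subset M_j$ be open and nonempty. Suppose that there are diffeomorphisms $\Phi : \Src_1 \to \Src_2$ and $\Psi : \Rec_1 \to \Rec_2$ such that
\begin{align*}
L_{M_1,g_1,\Src_1,\Rec_1} f = \Psi^* (L_{M_2,g_2,\Src_2,\Rec_2} (\Phi_* f))
\end{align*}
for all $f \in C_0^\infty((0,\infty) \times \Src_1)$. Then there is an isometry $F : M_1 \to M_2$ with $F|_{\Src_1} = \Phi$ and $F|_{\Rec_1} = \Psi$.
\end{theorem}

The topology and the metric of $M_0$ are arbitrary and unknown, and any amount of trapping is allowed. Thus every closed orientable surface becomes uniquely determined once an arbitrarily small disc is replaced by a neck that opens to a Euclidean end.

Our second main result concerns boundary data for isotropic media in the half-space $\R^n_+ = \{x_n \ge 0\}$.

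\begin{theorem}
\label{thm_speed}
Let $n \ge 2$ and let $\Src, \Rec \subset \p \R^n_+$ be open and nonempty. Let $g_j = c_j^{-2} dx^2$, where $c_j \in C^\infty(\R^n_+)$ is positive and equal to one outside a compact set. If $\Lambda_{\R^n_+,g_1,\Src,\Rec} = \Lambda_{\R^n_+,g_2,\Src,\Rec}$, then $c_1 = c_2$. The same holds for the equation $\p_t^2 u = c^2 \Delta u$.
\end{theorem}

This follows from a result at a fixed frequency $k > 0$. Let $q \in C^\infty(\R^n_+)$ be real and compactly supported; its support may meet the boundary. For $f \in C_0^\infty(\p \R^n_+)$ we write $\Lambda_q f = \p_n u|_{\p \R^n_+}$, where $u$ is the outgoing solution of $(\Delta + k^2 - q) u = 0$ with boundary value $f$.

\begin{theorem}
\label{thm_potential}
Let $n \ge 2$ and $k > 0$, let $\Src, \Rec \subset \p \R^n_+$ be open and nonempty, and let $q_1, q_2$ be as above. Suppose that there are positive functions $\alpha \in C^\infty(\Src)$ and $\beta \in C^\infty(\Rec)$ such that
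\begin{align*}
\Lambda_{q_1} f = \beta \Lambda_{q_2} (\alpha f) \quad \text{on $\Rec$}
\end{align*}
for all $f \in C_0^\infty(\Src)$. Then $q_1 = q_2$.
\end{theorem}

The factors $\alpha$ and $\beta$ allow the sources and the receivers to be uncalibrated. In Section \ref{sec_examples} we observe that the conclusion of Theorem \ref{thm_surface} fails for two ends, that of Theorem \ref{thm_speed} for perturbations supported in a slab, and that of Theorem \ref{thm_potential} for $k = 0$. We do not know if Theorem \ref{thm_surface} extends to anisotropic metrics in dimensions $n \ge 3$.

\subsection{Previous results}

When $\Src = \Rec$, the hyperbolic problem is solved by the boundary control method of Belishev and Kurylev \cite{B87, BK} together with Tataru's unique continuation theorem \cite{T}; see \cite{HLOS} for complete manifolds. Sets with intersecting closures were treated in \cite{LO10}, and one-dimensional transmission data in \cite{R}. The method of \cite{LO14} was extended to lower order terms in \cite{KKLO} and to closed manifolds in \cite{LNOY}. Ylinen \cite{Y} proved uniqueness among closed manifolds whose normalized eigenfunctions satisfy $\norm{\phi}_{L^2(\Rec)} \ge c e^{-C\lambda^\theta}$ with $\theta < 1/2$, where $\lambda$ is the eigenvalue. His counterexample shows that this range is sharp. He also proved uniqueness when the metric is known on a connected open set meeting both $\Src$ and $\Rec$.

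At a fixed frequency, partial data problems were solved in \cite{KSU, Is, IUY10, GT}, and a solution of the smooth anisotropic Calder\'on problem with $\Src = \Rec$ has been given in the preprint \cite{OAI}. Much less is known for disjoint sets, see the survey \cite{KS}. Imanuvilov, Uhlmann and Yamamoto \cite{IUY11} proved uniqueness for interlacing arcs on the boundary of a planar domain, and Daud\'e, Kamran and Nicoleau \cite{DKN} constructed counterexamples on cylinders. There are results for a half-space and a slab \cite{LCU, LU, P}, some of which allow disjoint sets, but there the sets reach the exterior region where the medium is known. The main task in our proofs is to get to this region. We are not aware of an earlier fixed frequency uniqueness theorem for two arbitrary disjoint sets that lie inside the unknown region.

Several of our tools come from earlier work. The use of low frequencies to obtain a linear equation for the wave speed goes back to Lavrent'ev \cite{La}. Belishev \cite{B03} recovered a surface from an algebra of holomorphic functions. Stationary phase at critical points of holomorphic functions is due to Bukhgeim \cite{Bu}, and was used on surfaces in \cite{GT}. The imaginary part of the Green function is central in passive imaging, see e.g. \cite{AHN}. A kernel that solves the equation of one medium in its first variable and that of the other medium in its second, and the associated transfer of solutions, appear for $\Src = \Rec$ in \cite{OAI}. We construct such a kernel differently, and use no result of that paper.

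\section{Outline of the arguments and notations}
\label{sec_outline}

We work in the frequency domain. A solution of $(\Delta + k^2) u = 0$ near infinity is {\em outgoing} if it satisfies the Sommerfeld condition. For the operators that we consider, the outgoing problem is uniquely solvable for $k > 0$, and its solution is the limit of the $L^2$-solutions for $\im k > 0$. This is the limiting absorption principle, see e.g. \cite[Ch. 9]{Ta}. Hence, after a Fourier--Laplace transform in time, the hyperbolic data determine the corresponding outgoing data for all $k > 0$. We will often use the unique continuation property of $\Delta u = Vu$ with locally bounded $V$, from open sets and from Cauchy data.

Both proofs start from the same observation. As the coefficients are real, the data determine the incoming solutions as well as the outgoing ones. Their difference is a {\em standing wave}, that is, a solution with no source at all. Thus the two media carry a large family of standing waves that agree on $\Src$. We regard them as waves sent from infinity. We do not know which incident wave in one medium corresponds to a given incident wave in the other, but we will show that the correspondence essentially preserves the angular degree. This suffices to move $\Rec$ away from $\Src$ all the way to infinity.

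For surfaces, Section \ref{sec_low} determines the conformal structure and shows that the difference of the area forms is orthogonal to certain products of meromorphic functions. In Section \ref{sec_metric} we deduce that this difference vanishes, first near a curve from $\Rec$ to infinity and then everywhere.

For the half-space, Section \ref{sec_standing} constructs corresponding standing waves that are close to a given harmonic polynomial of high degree. In Section \ref{sec_continuation} we use them to transfer solutions in a ball from one medium to the other with no loss of radius. Two tangent balls then carry the data to the exterior region. Sections \ref{sec_standing} and \ref{sec_continuation} are independent of Sections \ref{sec_low} and \ref{sec_metric}.

We denote by $J_\nu$ the Bessel function and by $H_\nu$ the Hankel function of the first kind, and recall that
\begin{align}
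\label{recurrence}
H_{\nu+1}(t) = \frac{2\nu}{t} H_\nu(t) - H_{\nu-1}(t), \quad H_\nu'(t) + \frac{\nu}{t} H_\nu(t) = H_{\nu-1}(t).
\end{align}
For the classical theorems on Riemann surfaces we refer to \cite{Fo}.

\section{Low frequency waves on a surface with a Euclidean end}
\label{sec_low}

Until the last paragraph of Section \ref{sec_metric} we replace $\Src_j$ and $\Rec_j$ by small discs that have disjoint closures and correspond under $\Phi$ and $\Psi$. By enlarging $r_0$ and rescaling both metrics by the same constant, we may assume that $r_0 = 1$ for both surfaces and that the closed discs lie in the interior of the compact parts. We omit the index $j$ when only one surface is considered.

We write $w = r e^{i\theta}$ on the end and denote by $\hat u_m(r)$ the Fourier coefficients of $u$ in $\theta$. Adding a point $p$ with the coordinate $1/w$ gives a compact Riemann surface $X = M \cup \{p\}$. We denote by $\G(k) f$ the outgoing solution of $-(\Delta_g + k^2) u = f$, and by $\G(-k) f = \bar{\G(k) \bar f}$ the incoming one.

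\subsection{The limit of zero frequency}

We have $|H_0(t)| \le |H_1(t)|$ for small $t > 0$. By (\ref{recurrence}) and induction, there is $t_0 > 0$ such that
\begin{align}
\label{hankel_ratio}
|H_{m-1}(t)| \le t |H_m(t)|, \quad m \ge 2,\ 0 < t \le t_0.
\end{align}
Let $\mu$ be the Fourier multiplier on $\p M_0$ with the symbol $\mu_m = k H_{|m|}'(k) / H_{|m|}(k)$. A solution on the end is outgoing if and only if $\p_r u = \mu u$ on $\p M_0$. By (\ref{recurrence}) and (\ref{hankel_ratio}), $\mu_m + |m| \to 0$ uniformly in $m \ne 0$ as $k \to 0$. Moreover, $\mu_0 \log k \to 1$, and the Wronskian identity gives $\im \mu_m = 2 \pi^{-1} |H_{|m|}(k)|^{-2}$. For $k = 0$ we set $\mu_m = -|m|$.

\begin{lemma}
\label{lem_limit}
For small $k > 0$, $f \in L^2(M_0)$ and $\psi \in L^2(\p M_0)$, the problem
\begin{align}
\label{bvp}
-(\Delta_g + k^2) u = f \quad \text{in $M_0$}, \qquad (\p_r - \mu) u = \psi \quad \text{on $\p M_0$},
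\end{align}
has a unique solution. Write $u = c + u'$ where $c = \hat u_0(1)$. Then the operator $(f,\psi) \mapsto u' \in H^1(M_0)$ converges in norm as $k \to 0$, and
\begin{align}
\label{zero_mode}
-2\pi \mu_0 c = \int f\, dA + \int \psi\, d\theta + O(k^2 |\log k|) (\norm{f} + \norm{\psi}).
\end{align}
If the two integrals add up to zero, then $u$ converges to the solution of (\ref{bvp}) with $k = 0$ and $c = 0$.
\end{lemma}
\begin{proof}
The weak form of (\ref{bvp}) is $Q_k(u,\phi) = \int f \bar\phi\, dA + \int \psi \bar\phi\, d\theta$, where
\begin{align*}
Q_k(u,\phi) = \int_{M_0} \big( (du, d\bar\phi)_g - k^2 u \bar\phi \big) dA - \int_{\p M_0} (\mu u) \bar\phi\, d\theta.
\end{align*}
On the functions with zero mean on $\p M_0$, the form $Q_k$ converges in norm to the coercive form $Q_0$. Testing with such functions and with $\phi = 1$ gives
\begin{align*}
\norm{u'}_{H^1} &\le C(\norm{f} + \norm{\psi} + k^2 |c|), \\
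-2\pi \mu_0 c &= \int f\, dA + \int \psi\, d\theta + k^2 \int u\, dA.
\end{align*}
Hence $|c| \le C |\log k| (\norm{f} + \norm{\psi})$. This implies uniqueness, and existence follows from the Fredholm alternative. The remaining claims follow by inserting the bound for $c$ in the two tested equations.
\end{proof}

In particular, if $f \in C_0^\infty(M_0)$ has integral zero, then $\G(k) f$ converges to the solution $\G(0) f$ of $-\Delta_g u = f$ that vanishes at $p$.

Let $e_m(k)$ be the solution of (\ref{bvp}) with $f = 0$ and $\psi = e^{im\theta}$ if $m \ne 0$, and with $f = 0$ and $\psi = -\mu_0$ if $m = 0$. It extends to a solution on $M$ all of whose Fourier modes, except the $m$th, are outgoing. It converges to a harmonic function $e_m(0)$, where
\begin{align*}
e_0(0) = 1, \qquad e_m(0) = (2|m|)^{-1} r^{|m|} e^{im\theta} + O(r^{-1}), \quad m \ne 0.
\end{align*}
On the end, these limits hold in $L^2$ of each circle $|w| = r$, locally uniformly in $r$. Indeed, the $m$th mode solves an ordinary differential equation with convergent Cauchy data, and the outgoing factors $H_l(kr)/H_l(k)$ are bounded by one in modulus and converge to $r^{-l}$.

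We denote the standing wave by $\mathcal U(k) f = (\G(k) f - \G(-k) f) / 2i$.

\begin{lemma}
\label{lem_standing}
There are numbers $\epsilon_m = \epsilon_m(k) > 0$, independent of the surface and satisfying $\epsilon_{m+1} \le k^2 \epsilon_m$, and functionals $\xi_m = \xi_m(k)$ on $L^2(M_0)$, converging in norm as $k \to 0$, such that for all $\ell \ge 0$
\begin{align*}
\mathcal U(k) f = \sum_{|m| \le \ell + 1} \epsilon_{|m|} \xi_m(f) e_m(k) + O(k^4 \epsilon_\ell \norm{f}) \quad \text{in $L^2(M_0)$}.
\end{align*}
The limit of $(\xi_m)_{|m| \le \ell}$ maps $C_0^\infty(\Rec)$ onto $\C^{2\ell+1}$.
\end{lemma}
\begin{proof}
Let $u = \G(-k) f$. Then $\mathcal U(k) f$ solves (\ref{bvp}) with no interior source and with $\hat \psi_m = (\im \mu_m) \hat u_m(1)$. We set $\epsilon_{|m|} = \im \mu_m$ and $\xi_m(f) = \hat u_m(1)$ for $m \ne 0$, and
\begin{align*}
\epsilon_0 = |\mu_0|^{-2} \im \mu_0 = k^{-2} \epsilon_1, \quad \xi_0(f) = -\bar{\mu_0}\, \hat u_0(1).
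\end{align*}
By (\ref{hankel_ratio}) we have $\epsilon_{m+1} \le k^2 \epsilon_m$. By Lemma \ref{lem_limit} the functionals converge, and the modes $|m| \ge \ell + 2$ of $\psi$ have total norm $O(k^4 \epsilon_\ell \norm{f})$. As they have zero mean, the same lemma gives the expansion.

The limit of $\xi_0(f)$ is $(2\pi)^{-1} \int f\, dA$. If this vanishes, the limits of the other $\xi_m(f)$ are the Taylor coefficients of $\G(0) f$ at $p$ with respect to $1/w$ and $1/\bar w$. By the Riemann--Roch theorem, a meromorphic function with its only pole in $\Rec$ can have any prescribed finite jet at $p$. If it vanishes at $p$ and we cut it off near the pole, then it and its conjugate are of the form $\G(0) f$ with $f \in C_0^\infty(\Rec)$. Surjectivity follows.
\end{proof}

\subsection{From the data to the conformal structure}

\begin{proposition}
\label{prop_conformal}
Under the assumptions of Theorem \ref{thm_surface}, and for a suitable orientation of $M_2$, there is a biholomorphic map $F : X_1 \to X_2$ such that $F(p_1) = p_2$, $F|_{\Src_1} = \Phi$ and $F|_{\Rec_1} = \Psi$. Moreover, $F^* g_2 = g_1$ on $\Src_1 \cup \Rec_1$.
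\end{proposition}
\begin{proof}
For $f \in C_0^\infty(\Src_1)$ and $k > 0$ we have
\begin{align}
\label{data_k}
\G_1(k) f = \Psi^* \G_2(k) \Phi_* f \quad \text{on $\Rec_1$}.
\end{align}
Multiplying by $\mu_0$ and using (\ref{zero_mode}), we see that $\Phi$ preserves area. Thus (\ref{data_k}) holds for $k = 0$ if $f$ has integral zero, and by approximation $f$ may then be a compactly supported distribution in $\Src_1$.

Let $\mathcal A_j$ be the algebra of meromorphic functions on $X_j$ that vanish at $p_j$ and have their poles in $\Src_j$. Each $a \in \mathcal A_1$, regarded as a principal value distribution, equals $\G_1(0) f$ with $f$ supported on its poles. Hence $a \circ \Psi^{-1}$ extends from $\Rec_2$ to a distribution $\tilde a$ on $X_2$ that vanishes at $p_2$ and is harmonic away from the images of the poles under $\Phi$.

Let us apply this to a nonconstant $a$ and to $a^2$. Then $\tilde a$ and $\tilde a^2$ are harmonic on $\Rec_2$, so $\p \tilde a$ or $\bar \p \tilde a$ vanishes there identically. We orient $M_2$ so that $\tilde a$ is holomorphic, and then so is $\Psi$. Now every $\tilde a$ is holomorphic on $\Rec_2$, and hence away from finitely many points. Since it is a distribution, its singularities are at most poles.

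By symmetry, $a \mapsto \tilde a$ is an isomorphism $\mathcal A_1 \to \mathcal A_2$. By the Riemann--Roch theorem, $\mathcal A_j$ separates points, its only common zero is $p_j$, and its field of fractions is the field of all meromorphic functions on $X_j$. An isomorphism of these fields over $\C$ is induced by a biholomorphic map $F$, that is, $a = \tilde a \circ F$. It follows that $F = \Psi$ on $\Rec_1$ and $F(p_1) = p_2$. Taking $a$ with its only pole at $y \in \Src_1$ gives $F(y) = \Phi(y)$.

On $\Src_1$ the map $F$ is conformal and preserves area, so it is an isometry there. On $\Rec_1$ the function (\ref{data_k}) solves the Helmholtz equations of the two conformal metrics $g_1$ and $F^* g_2$, so these agree wherever it is nonzero. By unique continuation, this is a dense subset of $\Rec_1$ for a suitable $f$.
\end{proof}

From now on we identify the surfaces by $F$ and write $X$, $M$, $p$, $\Src$ and $\Rec$ without indices. The two coordinates $w$ may differ, but they are comparable in modulus. The two-form
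\begin{align*}
\delta = dA_1 - dA_2
\end{align*}
is smooth on $M$, vanishes on $\Src \cup \Rec$, and is real analytic in a punctured neighborhood of $p$. We need to show that $\delta = 0$. As the Green functions are symmetric, the roles of $\Src$ and $\Rec$ are now interchangeable.

\subsection{From standing waves to orthogonality relations}

\begin{proposition}
\label{prop_orthogonality}
Let $\ell \ge 0$ be an integer. Let $a$ and $b$ be holomorphic on $M$ outside finite subsets of $\Rec$ and $\Src$, respectively, and suppose that $a = O(r^\ell)$ and $b = O(r^{-\ell-3})$ as $r \to \infty$. Then
\begin{align}
\label{orthogonality}
\int_M a \bar b\, \delta = 0.
\end{align}
\end{proposition}
\begin{proof}
We cut off $a$ and $\bar b$ near their singularities in $\Rec$ and $\Src$, and denote the resulting smooth functions by $u$ and $v$. This does not change the integral. The function $f = -\Delta_{g_1} u = -\Delta_{g_2} u$ is in $C_0^\infty(\Rec)$ and has integral zero, since $a$ has no flux through a large circle. Thus there are constants $c_m$ such that
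\begin{align*}
u = \G_1(0) f + \sum_{|m| \le \ell} c_m e^1_m(0).
\end{align*}

By Lemma \ref{lem_standing}, for small $k$ we can solve the equations $\epsilon_{|m|} \xi^1_m(f_k) = c_m$, $|m| \le \ell$, with $f_k \in C_0^\infty(\Rec)$ and $\norm{f_k} \le C / \epsilon_\ell$. We define
\begin{align*}
u^j(k) = \G_j(k) f + \sum_{|m| \le \ell+1} \epsilon_{|m|} \xi^j_m(f_k) e^j_m(k), \quad j = 1,2.
\end{align*}
The coefficients with $|m| = \ell + 1$ are $O(k^2)$, so $u^1(k) \to u$. On $\Src$ we have $\G_1(k) f = \G_2(k) f$ and $\mathcal U_1(k) f_k = \mathcal U_2(k) f_k$, whence
\begin{align}
\label{almost_match}
u^1(k) - u^2(k) = O(k^4) \quad \text{in $L^2(\Src)$}.
\end{align}
The functions $e^2_m(0)$ are linearly independent on $\Src$ by unique continuation. Therefore (\ref{almost_match}) implies that the coefficients in $u^2(k)$ converge too. The limit of $u^2(k)$ differs from $u$ by a harmonic function on $M$ that vanishes on $\Src$, so $u^2(k) \to u$.

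Let us fix $j$ and apply Green's formula on the part $M_r$ of $M$ enclosed by the circle of radius $r$ in the end of $g_j$. Writing $U = u^j(k)$, we get
\begin{align*}
k^2 \int_{M_r} U v\, dA_j + I_j(k) &= -r \int_0^{2\pi} (v \p_r U - U \p_r v)\, d\theta, \\
I_j(k) &:= \int_\Rec f v\, dA_j + \int_\Src U \Delta_{g_j} v\, dA_j.
\end{align*}
On the end, $v$ contains only the modes $r^{-|m|} e^{im\theta}$ with $|m| \ge \ell + 3$. The corresponding modes of $U$ are outgoing, so (\ref{recurrence}) and (\ref{hankel_ratio}) give
\begin{align*}
\big| \hat U_m'(r) + |m| r^{-1} \hat U_m(r) \big| \le k^2 r |\hat U_m(r)|, \quad kr \le t_0.
\end{align*}
Hence the boundary term is at most $k^2 r^2 \norm{U(r,\cdot)} \norm{v(r,\cdot)}$, with norms in $L^2(d\theta)$. We divide by $k^2$, let $k \to 0$, and then let $r \to \infty$. As $r^2 \norm{u(r,\cdot)} \norm{v(r,\cdot)} = O(r^{-1})$, we obtain
\begin{align*}
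\int_M u v\, dA_j = -\lim_{k \to 0} k^{-2} I_j(k).
\end{align*}
The metrics agree on $\Src \cup \Rec$, so $I_1(k) - I_2(k) = O(k^4)$ by (\ref{almost_match}). The claim follows.
\end{proof}

\section{Determination of the metric on a surface}
\label{sec_metric}

We denote by $V$ the component of $M \setminus \supp(\delta)$ that contains $\Rec$.

\subsection{From orthogonality relations to critical points}

\begin{lemma}
\label{lem_critical}
Let $\Theta$ be a meromorphic function on $X$ whose zeros lie in $\Src$ and whose poles lie in $V \cup \{p\}$. Then $\delta$ vanishes at every simple zero $z_0 \in M$ of $d\Theta$.
\end{lemma}
\begin{proof}
Let us first show that (\ref{orthogonality}) remains valid if $a$ is meromorphic with poles in $V \cup \{p\}$. Subtracting a function with poles in $\Rec \cup \{p\}$ and the same principal part at $p$, we may assume that $a$ is holomorphic near the compact set $X \setminus V$. Let $y_0 \in \Rec$. As $V$ is connected, the Runge theorem on the open surface $X \setminus \{y_0\}$ shows that $a$ is a uniform limit on $X \setminus V$ of functions holomorphic away from $y_0$. The form $\bar b \delta$ is integrable, so we can pass to the limit in (\ref{orthogonality}).

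We may assume that $z_0 \notin \Src \cup V$. Let $N$ be large. We choose meromorphic $a$ and $b$, with poles in $\Rec$ and in $\Src$ respectively, such that $a(z_0) = b(z_0) = 1$ and both vanish to order $N$ at $p$ and at the other zeros of $d\Theta$ in $\supp(\delta)$. For $m = 1,2,\dots$ the pair $(a\Theta^m, b\Theta^{-m})$ is admissible in (\ref{orthogonality}), with $\ell$ equal to $m$ times the order of the pole of $\Theta$ at $p$. Hence
\begin{align*}
\int_M e^{2im \arg \Theta} a \bar b\, \delta = 0.
\end{align*}
The phase has a non-degenerate critical point at $z_0$. At $p$ and at the other critical points, the form $\delta$, the vector field $\nabla \arg \Theta / |\nabla \arg \Theta|^2$ and their derivatives have at most power singularities. Thus for large $N$ we may integrate by parts twice away from $z_0$, which gives a contribution $O(m^{-2})$. By stationary phase, the modulus of the integral is $c m^{-1} |\delta(z_0)| + O(m^{-2})$ with $c > 0$. Therefore $\delta(z_0) = 0$.
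\end{proof}

For $y \in M$ let $\varphi_y$ be a real harmonic function on $X \setminus \{y,p\}$ with the singularities $\log|z - y|$ at $y$ and $\log|w|$ at $p$, and let $\omega_y = 2 \p \varphi_y$. In a local coordinate,
\begin{align}
\label{third_kind}
\omega_y = \big( (z-y)^{-1} + h(z,y) \big) dz,
\end{align}
where $h$ is smooth and holomorphic in $z$. If $\Theta$ has the divisor $\sum_i (y_i - p)$, then $d\Theta/\Theta = \sum_i \omega_{y_i}$.

\begin{lemma}
\label{lem_weights}
Let $x_0 \in \Src$, $y \in V$ and $0 < \epsilon < 1$. Then $\delta$ vanishes at every simple zero of $\omega_{x_0} - \epsilon \omega_y$ in $M$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the genus of $X$ and let $D \subset \Rec$ be a closed disc. The classes of the divisors $\sum_{i \le \gamma} (y_i - p)$ with $y_i \in D$ cover an open subset of the Jacobian of $X$. The Jacobian is a compact connected group, so for large $N_0$ every class is represented by $\sum_{i \le N_0} (y_i - p)$ with $y_i \in D$. By Abel's theorem, for each $N$ there is a meromorphic function $\Theta_{y,N}$ with a divisor of the form
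\begin{align*}
N(y - p) + \sum_{i \le N_0} (y_i - p), \quad y_i \in D.
\end{align*}
We define $\Theta_{x_0,N}$ in the same way, with the same $N_0$ and a closed disc in $\Src$. Then Lemma \ref{lem_critical} applies to $\Theta = \Theta_{x_0,N} / \Theta_{y, \lfloor \epsilon N \rfloor}$. As $N \to \infty$, the forms $N^{-1} d\Theta / \Theta$ converge to $\omega_{x_0} - \epsilon \omega_y$ uniformly near each point of $M \setminus (\Src \cup V)$. By Hurwitz's theorem, a simple zero of the limit in this set is a limit of simple zeros of $d\Theta$. The claim follows since $\delta$ is continuous.
\end{proof}

\subsection{From critical points to the whole surface}

\begin{lemma}
\label{lem_end}
The set $V$ contains a punctured neighborhood of $p$.
\end{lemma}
\begin{proof}
Let $x_0 \in \Src$. Only finitely many gradient lines of $\varphi_{x_0}$ end at its critical points, so there is an ascending gradient line that starts in $\Rec$ and tends to $p$. We will show that it stays in $V$. Then $V$ meets every neighborhood of $p$, and the claim follows from the analyticity of $\delta$ there.

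Suppose that the line has a first point outside $V$. We take a coordinate $z$ centered at this point with $\omega_{x_0} = dz$. The line is then the real axis, and $-s \in V$ for small $s > 0$. By (\ref{third_kind}), the zeros of $\omega_{x_0} - \epsilon \omega_y$ near the origin are the solutions of
\begin{align*}
z - y = \epsilon \big( 1 + (z-y) h(z,y) \big).
\end{align*}
By the implicit function theorem there is $\eta > 0$ such that, for $|y| < \eta$ and $0 \le \epsilon < \eta$, this equation has a simple root $Z_\epsilon(y)$ depending smoothly on $(\epsilon,y)$, the map $Z_\epsilon$ is open, and
\begin{align*}
Z_\epsilon(y) = y + \epsilon + O(\epsilon^2).
\end{align*}
Let $y \in V$ satisfy $|y| < \eta$. By Lemma \ref{lem_weights} and openness, $\delta$ vanishes near $Z_\epsilon(y)$. As $\epsilon \mapsto Z_\epsilon(y)$ is a path starting from $y$, we conclude that $Z_\epsilon(y) \in V$.

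Let us fix a small $s > 0$ and a small closed disc $D \subset V$ centered at $-s$. For large $N$, the $N$th iterate of $Z_{s/N}$ maps $D$ into $V$, and it converges uniformly to $y \mapsto y + s$ as $N \to \infty$. By Brouwer's fixed point theorem its image contains the origin for large $N$. This is a contradiction.
\end{proof}

Lemma \ref{lem_end} applies equally to the component of $M \setminus \supp(\delta)$ containing $\Src$. Hence the two components coincide, and $\Src \subset V$. Let $z_0 \in M \setminus \Src$. We choose a meromorphic function $\Theta$ with its only pole in $\Src$ and with a simple zero of $d\Theta$ at $z_0$. After adding a large constant to $\Theta$, its zeros lie in $\Src$ as well. Lemma \ref{lem_critical} gives $\delta(z_0) = 0$. Thus $\delta = 0$, that is, $F$ is an isometry.

It remains to return to the original sets, with the surfaces still identified by $F$. Let $G$ be the kernel of $\G(k)$ for some $k > 0$. For $x$ in the original set $\Rec_1$, the data give $G(x,\cdot) = G(\Psi(x),\cdot)$ on the small disc $\Src$. By unique continuation these two functions have the same singular point, so $\Psi(x) = x$. Similarly, for $y$ in the original set $\Src_1$, the functions $G(\cdot,y)$ and $G(\cdot,\Phi(y))$ agree on $\Rec$ up to the Jacobian of $\Phi$ at $y$, so $\Phi(y) = y$. This proves Theorem \ref{thm_surface}.

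\section{Standing waves in the half-space}
\label{sec_standing}

We turn to Theorem \ref{thm_potential}. By scaling and shrinking, we may assume that $k = 1$ and that $\Src$ and $\Rec$ are bounded and disjoint. We write $\Gamma = \{x_n = 0\}$, extend $q_j$ evenly to $\R^n$, and set $P_j = \Delta + 1 - q_j$. From now on, {\em all solutions are odd in $x_n$}. They are of class $C^2$ and smooth up to $\Gamma$ from either side. We call $\p_n u|_\Gamma$ the {\em trace} of $u$. A solution on a connected set is determined by its trace on any nonempty open subset of $\Gamma$.

Let $\G_j$ be the outgoing inverse of $-P_j$ on odd functions. Let $G_j(x,y)$ be the outgoing Dirichlet Green function of the half-space, extended to be odd in each variable. It is symmetric. We write
\begin{align*}
h_j(x,y) = \p_{y_n} G_j(x,y), \quad y \in \Gamma, \qquad \lambda_j(x,y) = \p_{x_n} h_j(x,y), \quad x, y \in \Gamma.
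\end{align*}
Off the diagonal, $\lambda_j$ is the kernel of $\Lambda_{q_j}$. Hence the assumption reads
\begin{align}
\label{data_kernel}
\lambda_1(x,y) = \alpha(x) \beta(y) \lambda_2(x,y), \quad x \in \Src,\ y \in \Rec.
\end{align}

Let $\H = \bigoplus_{m \ge 1} \H_m$ be the space of functions in $L^2(S^{n-1})$ that are odd in the last variable, decomposed into spherical harmonics of degree $m$. We write $\psi_m$ for the component of $\psi \in \H$ in $\H_m$, and $\Pi_\ell$ for the projection onto the degrees $m \le \ell$. We regard an odd function $u$ on $B_\rho = B(0,\rho)$ as an $\H$-valued function $u(r)$ of $r = |x|$, and define
\begin{align*}
\norm{u}_{\ell,\rho} = \sup_{0 < r < \rho} r^{-\ell} \norm{u(r)}.
\end{align*}

Taking the trace maps the polynomials $r^m Y$, $Y \in \H_m$, bijectively onto the homogeneous polynomials of degree $m-1$ on $\Gamma$. The lowest nonzero term in the one-sided Taylor series of a solution $u$ at $0$ is harmonic and vanishes on $\Gamma$, so it is of the form $r^m Y$. Hence $u = O(r^\ell)$ if and only if the trace of $u$ is $O(r^{\ell-1})$, and in this case the trace determines $\lim_{r \to 0} r^{-\ell} u(r) \in \H_\ell$ in a way that does not depend on the potential.

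\subsection{Standing waves with a zero of high order}

In this subsection we omit the index $j$. For $\psi \in \H$ we define
\begin{align*}
E_0 \psi(x) = \int_{S^{n-1}} e^{ix \cdot \omega} \psi(\omega)\, d\omega, \qquad E\psi = (I - \G q) E_0 \psi.
\end{align*}
Then $u = E\psi$ solves $Pu = 0$ in $\R^n$ and $u = E_0 \psi - \G_0(qu)$, where $\G_0$ corresponds to $q = 0$. Let $e(x) \in \H$ be defined by $E\psi(x) = (\psi, e(x))$. It is smooth in $x \in \R^n_+$. As $q$ is real, the resolvent identity gives
\begin{align*}
\G - \G^* = (I - \G q)(\G_0 - \G_0^*)(I - q \G^*),
\end{align*}
and $\G_0 - \G_0^*$ is a positive multiple of $i E_0 E_0^*$. Hence there is a constant $c_n > 0$ such that
\begin{align}
\label{stone}
\im G(\cdot,y) = c_n E(e(y)).
\end{align}

Let $\nu = m + n/2 - 1$ and
\begin{align*}
A_m(r) &= 2^\nu \Gamma(\nu+1) r^{1-n/2} J_\nu(r), \qquad \sigma_m = \frac{(2\pi)^{n/2} i^m}{2^\nu \Gamma(\nu+1)}, \\
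D_m(r) &= \frac{i\pi}{2^{\nu+1} \Gamma(\nu+1)} r^{1-n/2} H_\nu(r).
\end{align*}
Separation of variables shows that, if $\supp(q) \subset B_\rho$ and $u = E\psi$, then
\begin{align}
\label{lippmann}
u_m(r) = \sigma_m A_m(r) \psi_m - \int_0^\rho A_m(r_<) D_m(r_>) (qu)_m(s) s^{n-1} ds,
\end{align}
where $r_< = \min(r,s)$ and $r_> = \max(r,s)$. We have $|\sigma_{m+1}/\sigma_m| = (2m+n)^{-1}$. Moreover, for $m \ge 1$ and $0 < r \le \rho$,
\begin{align}
\label{bessel}
|A_m(r) - r^m| \le C_\rho m^{-1} r^m, \quad |D_m(r)| \le C_\rho m^{-1} r^{2-n-m}.
\end{align}
The first bound follows from the power series. For the second, let $t_\nu$ be the supremum of $|H_\nu(r)| (r/2)^\nu / \Gamma(\nu)$ on $(0,\rho]$. By (\ref{recurrence}) we have $t_{\nu+1} \le t_\nu + \rho^2 t_{\nu-1} / (4\nu(\nu-1))$ for $\nu \ge 2$, so $t_\nu$ is bounded.

\begin{lemma}
\label{lem_high_order}
Let $\supp(q) \subset B_\rho$. There is $C > 0$ such that, if $\ell$ is large and $u = E\psi$ is $O(r^\ell)$ at the origin, then
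\begin{align*}
\norm{u - \sigma_\ell r^\ell \psi_\ell}_{\ell,\rho} \le C \ell^{-1} |\sigma_\ell| \norm{\psi}, \qquad \norm{\Pi_{\ell-1} \psi} \le C \ell^{-1} \norm{\psi}.
\end{align*}
\end{lemma}
\begin{proof}
For $m \le \ell$ let $\eta_m = \int_0^\rho D_m(s) (qu)_m(s) s^{n-1} ds$. By (\ref{bessel}),
\begin{align}
\label{eta}
\norm{\eta_m} \le C m^{-1} \rho^{\ell-m} \norm{u}_{\ell,\rho}.
\end{align}
For these $m$ we rewrite (\ref{lippmann}) as $u_m = A_m (\sigma_m \psi_m - \eta_m) + v_m$, where
\begin{align*}
v_m(r) = \int_0^r \big( A_m(r) D_m(s) - D_m(r) A_m(s) \big) (qu)_m(s) s^{n-1} ds.
\end{align*}
For $m > \ell$ we set $v_m = u_m - \sigma_m A_m \psi_m$, which is the integral term in (\ref{lippmann}).

Let us multiply the kernel defining $v_m$ by $s^{n-1} (s/r)^\ell$. By (\ref{bessel}) the result is bounded by $Cs/\ell$ if $m > \ell$, and by $C m^{-1} (s/r)^{\ell-m} s 1_{s<r}$ if $m \le \ell$. Considering $m \ge \ell/2$ and $m < \ell/2$ separately, we get the bound
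\begin{align*}
C \big( \ell^{-1} + (s/r)^{\ell/2} 1_{s<r} \big) s
\end{align*}
for all $m$. Its integral over $0 < s < \rho$ is $O(\ell^{-1})$. Hence $v = \sum_m v_m$ satisfies $\norm{v}_{\ell,\rho} \le C \ell^{-1} \norm{u}_{\ell,\rho}$.

As $u$ and $v$ are $O(r^\ell)$, we must have $\sigma_m \psi_m = \eta_m$ for $m < \ell$. Therefore
\begin{align*}
u = A_\ell (\sigma_\ell \psi_\ell - \eta_\ell) + \sum_{m > \ell} \sigma_m A_m \psi_m + v.
\end{align*}
Using $|\sigma_m| \rho^{m-\ell} \le |\sigma_\ell| (\rho/2\ell)^{m-\ell}$ for $m > \ell$, together with (\ref{bessel}) and (\ref{eta}), we get
\begin{align*}
\norm{u - \sigma_\ell r^\ell \psi_\ell}_{\ell,\rho} \le C \ell^{-1} \big( \norm{u}_{\ell,\rho} + |\sigma_\ell| \norm{\psi} \big).
\end{align*}
For large $\ell$ this yields $\norm{u}_{\ell,\rho} \le 2 |\sigma_\ell| \norm{\psi}$ and the first claim. For $m < \ell$, (\ref{eta}) now gives
\begin{align*}
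\norm{\psi_m} \le C \rho^{\ell-m} \frac{m!}{\ell!} \norm{\psi} \le \frac{C}{\ell} \frac{\rho^{\ell-m}}{(\ell-m-1)!} \norm{\psi},
\end{align*}
and the second claim follows by summation.
\end{proof}

A translation of the origin along $\Gamma$ multiplies $\psi$ by an exponential. The next lemma compares the degrees at two centers. Its proof follows the standard argument for finite sections of Toeplitz operators, see e.g. \cite{BS}.

\begin{lemma}
\label{lem_sections}
Let $d \in \Gamma$ and let $\tau$ be multiplication by $e^{i d \cdot \omega}$ on $\H$. There is $c > 0$ such that $\norm{\Pi_\ell \tau \phi} \ge c \norm{\phi}$ for all large $\ell$ and all $\phi \in \Pi_\ell \H$.
\end{lemma}
\begin{proof}
Let us regard $Y \in \H_m$ as a homogeneous polynomial. Multiplication by $d \cdot \omega$ is the sum of the bounded operators $a_\pm : \H_m \to \H_{m \pm 1}$ given by
\begin{align*}
a_- Y = (2m+n-2)^{-1} d \cdot \nabla Y, \quad a_+ Y = (d \cdot x) Y - |x|^2 a_- Y.
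\end{align*}
Differentiating the second formula gives
\begin{align*}
(2m+n) [a_-, a_+] Y = |d|^2 Y - 4 a_+ a_- Y.
\end{align*}
Thus $[a_-,a_+]$ is compact, and so is $\tau - e^{ia_+} e^{ia_-}$.

If the claim is false, then along a sequence $\ell \to \infty$ there are unit vectors $\phi^\ell \in \Pi_\ell \H$ with $\Pi_\ell \tau \phi^\ell \to 0$. Any weak limit point $\phi$ satisfies $\tau \phi = 0$, so $\phi^\ell \to 0$ weakly. By compactness, $\Pi_\ell e^{ia_+} e^{ia_-} \phi^\ell \to 0$. As $a_-$ lowers and $a_+$ raises the degree,
\begin{align*}
\phi^\ell = e^{-ia_-} \Pi_\ell e^{-ia_+} \big( \Pi_\ell e^{ia_+} e^{ia_-} \phi^\ell \big) \to 0,
\end{align*}
which is a contradiction.
\end{proof}

\subsection{From the data to matching standing waves}

Let us choose the origin in $\Src$. Multiplying $\alpha$ and $\beta$ by reciprocal constants, we may assume that $\alpha(0) = 1$. We say that solutions $u_j$ of $P_j u_j = 0$ in $B_\rho$, $j=1,2$, {\em match} if $\p_n u_1 = \alpha \p_n u_2$ on $\Src \cap B_\rho$. Either of them then determines the other.

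\begin{proposition}
\label{prop_matching}
Suppose that (\ref{data_kernel}) holds. For $\ell \ge 1$ there are linear maps $W^j_\ell$ from $\H_\ell$ to solutions of $P_j u = 0$ in $\R^n$ such that, for all $Y \in \H_\ell$,
\begin{itemize}
\item[(i)] $W^1_\ell Y$ and $W^2_\ell Y$ match,
\item[(ii)] $r^{-\ell} (W^j_\ell Y)(r) \to Y$ as $r \to 0$,
\item[(iii)] $\| W^j_\ell Y - r^\ell Y \|_{\ell,\rho} \le C_\rho \ell^{-1} \norm{Y}$ for every $\rho > 0$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $y_0 \in \Rec$, and let $\mathcal M^j_\ell \subset \H$ be the span of the tangential derivatives of $\p_n e_j(y)$ at $y_0$ of order less than $\ell$. We take the imaginary part of (\ref{data_kernel}), differentiate in $y$ and use (\ref{stone}). This shows that for every $\psi^1 \in \mathcal M^1_\ell$ there is $\psi^2 \in \mathcal M^2_\ell$ such that $E_1 \psi^1$ and $E_2 \psi^2$ match.

Let us study one of the spaces $\mathcal M_\ell$ for large $\ell$. Its dimension is at most $\dim \Pi_\ell \H$, which is the dimension of the polynomials of degree less than $\ell$ on $\Gamma$. If $\psi \perp \mathcal M_\ell$, then $E\psi = O(|x - y_0|^{\ell+1})$. Let $\tau = e^{-i y_0 \cdot \omega}$. Lemma \ref{lem_high_order}, applied with the center $y_0$, gives $\norm{\Pi_\ell \tau^{-1} \psi} \le C \ell^{-1} \norm{\psi}$ for such $\psi$. By duality, the distance from $\tau \phi$ to $\mathcal M_\ell$ is at most $C \ell^{-1} \norm{\phi}$ for $\phi \in \Pi_\ell \H$. Hence the orthogonal projection from $\tau \Pi_\ell \H$ to $\mathcal M_\ell$ is injective, and therefore bijective. Thus $\dim \mathcal M_\ell = \dim \Pi_\ell \H$, and each $\psi \in \mathcal M_\ell$ is of the form $\tau \phi + O(\ell^{-1} \norm{\phi})$ with $\phi \in \Pi_\ell \H$. By Lemma \ref{lem_sections},
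\begin{align}
\label{lower_bound}
\norm{\psi} \le C \norm{\Pi_\ell \psi}, \quad \psi \in \mathcal M_\ell.
\end{align}

Suppose now that $\psi \in \mathcal M_\ell$ and $E\psi = O(r^\ell)$ at the origin, and let $Y = \lim_{r \to 0} r^{-\ell} E\psi(r)$. The second estimate in Lemma \ref{lem_high_order} and (\ref{lower_bound}) give $\norm{\psi} \le C \norm{\psi_\ell}$. The first estimate gives $\norm{Y - \sigma_\ell \psi_\ell} \le C \ell^{-1} |\sigma_\ell| \norm{\psi}$. Hence there is $\ell_0$ such that
\begin{align}
\label{a_priori}
|\sigma_\ell| \norm{\psi} \le C \norm{Y}, \quad \ell \ge \ell_0.
\end{align}
Using the first estimate again, we have for each $\rho$ and all large $\ell$
\begin{align}
\label{a_priori2}
\| E\psi - r^\ell Y \|_{\ell,\rho} \le C_\rho \ell^{-1} \norm{Y}.
\end{align}

Consider the map that sends $\psi \in \mathcal M^1_\ell$ to the Taylor polynomial of degree $\ell - 1$ of the trace of $E_1 \psi$ at the origin. For $\ell \ge \ell_0$ it is injective by (\ref{a_priori}), and hence bijective. Given $\ell \ge 1$ and $Y \in \H_\ell$, let $\psi^1 \in \mathcal M^1_{\max(\ell,\ell_0)}$ be the element whose image is the trace of $r^\ell Y$. We choose $\psi^2$ as in the first paragraph and set $W^j_\ell Y = E_j \psi^j$. Then (i) holds, and so does (ii) since $\alpha(0) = 1$. For large $\ell$, (iii) is (\ref{a_priori2}) for the two potentials. The remaining finitely many $\ell$ are covered by enlarging $C_\rho$.
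\end{proof}

\section{Continuation of the data to the exterior region}
\label{sec_continuation}

\subsection{From matching standing waves to transfer of solutions}

We call a radius $r$ {\em regular} if $P_1$ has trivial Dirichlet kernel on $B_r$. The Dirichlet eigenvalues are continuous and strictly monotone in $r$, so the regular radii form an open set with countable complement.

\begin{lemma}
\label{lem_transfer}
Every solution $u$ of $P_1 u = 0$ in $B_\rho$ matches a unique solution $Tu$ of $P_2 (Tu) = 0$ in $B_\rho$. For regular $r < \rho$,
\begin{align*}
(Tu)(r) = u(r) + N_r u(r), \qquad \norm{Tu}_{L^2(B_r)} \le C_r \norm{u(r)}.
\end{align*}
Here $N_r$ is a compact operator on $\H$. On the set of regular radii, $N_r$ is norm continuous and $C_r$ is locally bounded, and neither depends on $u$ or $\rho$.
\end{lemma}
\begin{proof}
For $\phi \in \H$ and $r > 0$ we define on $B_r$
\begin{align*}
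\mathcal W^j_r \phi = \sum_{\ell \ge 1} r^{-\ell} W^j_\ell \phi_\ell.
\end{align*}
By Proposition \ref{prop_matching} (iii), this is the harmonic extension of $\phi$ plus a series whose terms are bounded by $C \ell^{-1} \norm{\phi_\ell}$ in $C([0,r];\H)$. As $\sum \ell^{-2} < \infty$, the sum converges in $C([0,r];\H)$, and in $C^1$ on compact subsets of $B_r$ by elliptic regularity. Hence $\mathcal W^1_r \phi$ and $\mathcal W^2_r \phi$ are matching solutions. Their boundary values are $(I + N^j_r)\phi$, where $N^j_r$ is a norm limit of finite rank operators, locally uniformly in $r$. So $N^j_r$ is compact and norm continuous.

Let $r$ be regular. A solution of $P_1 v = 0$ in $C([0,r];\H)$ with zero boundary value vanishes. Indeed, $v$ differs from the $H^2 \cap H^1_0$ solution $v'$ of $\Delta v' = (q_1 - 1) v$ by a harmonic function with zero boundary value in $L^2$, so $v = v'$. Thus $(I + N^1_r)\phi = 0$ implies $\mathcal W^1_r \phi = 0$. If $\phi_\ell$ were the first nonzero component of $\phi$, then (ii) and (iii) would give $s^{-\ell} (\mathcal W^1_r \phi)(s) \to r^{-\ell} \phi_\ell \ne 0$ as $s \to 0$. So $\phi = 0$, and $I + N^1_r$ is invertible by the Fredholm alternative.

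It follows that $u = \mathcal W^1_r \phi$ in $B_r$ with $\phi = (I + N^1_r)^{-1} u(r)$. We set $Tu = \mathcal W^2_r \phi$ in $B_r$. By unique continuation, the definitions for different regular $r$ agree. The claims hold with $N_r = (N^2_r - N^1_r)(I + N^1_r)^{-1}$.
\end{proof}

\subsection{From transfer of solutions to data along a ray}

\begin{proposition}
\label{prop_ray}
Suppose that (\ref{data_kernel}) holds. Let $x_0 \in \Src$, $y_0 \in \Rec$, $s > 0$ and $y_1 = y_0 + s(y_0 - x_0)$. Suppose that $q_1 = q_2 = 0$ near $y_1$ and that $\Src \subset B(x_0, |y_1 - x_0|)$. Then
\begin{align*}
\lambda_1(x,y_1) = \frac{\alpha(x)}{\alpha(x_0)} \lambda_2(x,y_1), \quad x \in \Src.
\end{align*}
\end{proposition}
\begin{proof}
We take $x_0 = 0$ and $\alpha(0) = 1$, and let $T$ be as in Lemma \ref{lem_transfer}. We apply the same lemma with the center $y_0$, interchanging the two sets and the two potentials. This gives an operator $T'$ from solutions for $P_2$ to solutions for $P_1$ in balls centered at $y_0$, with $\beta(y_0) \p_n T'u = \beta \p_n u$ on $\Rec$. By continuity in $s$, we may assume that $r_0 = |y_1|$ is regular for $T$ and that $r_1 = |y_1 - y_0|$ is regular for $T'$.

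{\em Step 1: gluing.} We define
\begin{align*}
K(x,y) &= \big( T G_1(\cdot,y) \big)(x), && |x| < |y|, \\
K'(x,y) &= \beta(y_0) \big( T' G_2(x,\cdot) \big)(y), && |y - y_0| < |x - y_0|.
\end{align*}
By the bounds in Lemma \ref{lem_transfer}, $T$ and $T'$ commute with differentiation in the remaining variable. Thus both kernels are odd in each variable and are annihilated by $P_2$ in $x$ and by $P_1$ in $y$. Near $(0,y_0)$ on $\Src \times \Rec$ we have
\begin{align*}
\p_{x_n} \p_{y_n} K = \alpha^{-1} \lambda_1 = \beta \lambda_2 = \p_{x_n} \p_{y_n} K'.
\end{align*}
Unique continuation from the trace, first in $x$ and then in $y$, shows that $K = K'$ near $(0,y_0)$ in $\R^{2n}$. The difference $K - K'$ solves a Schr\"odinger equation with bounded potential on its domain $\mathcal O \subset \R^{2n}$, so it vanishes on the component of $\mathcal O$ containing $(0,y_0)$.

The path $(-t y_0, (1+t) y_0)$, $0 \le t \le s$, lies in $\mathcal O$. The slice of $\mathcal O$ at $y = y_1$ is $B_{r_0} \setminus \bar{B(y_0,r_1)}$, which is connected. Hence $\p_{y_n} K(\cdot,y_1)$ and $\p_{y_n} K'(\cdot,y_1)$ agree on this slice. The two balls are internally tangent at $y_1$, so together these functions define a solution $v$ of $P_2 v = 0$ on $\R^n \setminus \{y_1\}$. On $B_{r_0}$ we have $v = T h_1$, where we abbreviate $h_j = h_j(\cdot,y_1)$. For large $|x|$, the value $v(x)$ is a fixed bounded functional of the restriction of $G_2(x,\cdot)$ to a sphere, so $v$ is outgoing.

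{\em Step 2: the singularity has finite order.} Let $x$ be close to $y_1$, and write $d_0 = r_0 - |x|$ and $d_1 = |x - y_0| - r_1$. If $d_0 > 0$, we use Lemma \ref{lem_transfer} with the radius $r_0 - d_0/2$. If $d_1 > 0$, we use it for $T'$ with the radius $r_1 + d_1/2$. The constants are uniform since $r_0$ and $r_1$ are regular, and the Green functions have power singularities. Interior elliptic estimates therefore give $|v(x)| \le C \max(d_0,d_1)^{-N}$ for some $N$. The identity
\begin{align*}
\frac{r_0^2 - |x|^2}{r_0} + \frac{|x - y_0|^2 - r_1^2}{r_1} = \Big( \frac{1}{r_1} - \frac{1}{r_0} \Big) |x - y_1|^2
\end{align*}
shows that $\max(d_0,d_1) \ge c |x - y_1|^2$. Hence $|v(x)| \le C |x - y_1|^{-2N}$.

Near $y_1$, the function $v - h_2$ solves the free Helmholtz equation. Expanding it in spherical harmonics centered at $y_1$, we see that it is a smooth function plus finitely many terms $D_m Y_m$ with $Y_m \in \H_m$, $m \ge 1$. Moreover, $h_1 - h_2$ is smooth near $y_1$. So either $v - h_2$ has a removable singularity, or
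\begin{align}
\label{pole}
(v - h_1)(y_1 + z) = Q(z) + o(|z|^{-l}), \quad z \to 0,
\end{align}
where $Q \ne 0$ is harmonic on $\R^n \setminus \{0\}$ and homogeneous of degree $-l \le 1 - n$.

{\em Step 3: the singularity is removable.} Let $r = r_0 - \epsilon$ and $\epsilon \downarrow 0$. As $h_1 = O(|x - y_1|^{1-n})$, the functions $\epsilon^{(n-1)/2} h_1(r)$ are bounded in $\H$. They tend to zero locally uniformly away from one point of the sphere, and hence weakly. Since $N_r$ converges in norm to the compact operator $N_{r_0}$,
\begin{align}
\label{small}
\epsilon^{(n-1)/2} \norm{v(r) - h_1(r)} = \epsilon^{(n-1)/2} \norm{N_r h_1(r)} \to 0.
\end{align}
In the variable $z = (x - y_1)/\epsilon$, the spheres $|x| = r$ converge to the hyperplane $z \cdot y_1 = -|y_1|$. By (\ref{small}), the function $\epsilon^{n-1} (v - h_1)(y_1 + \epsilon z)$ tends to zero in $L^2$ on these rescaled spheres. If (\ref{pole}) held, then $Q$ would vanish on the hyperplane, since $l \ge n-1$. By homogeneity it would vanish on a half-space, and so identically. This excludes (\ref{pole}).

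Thus $v - h_2$ is an outgoing solution on the whole of $\R^n$, and it vanishes. In particular $T h_1 = h_2$ in $B_{r_0}$, which is the claim.
\end{proof}

\subsection{Determination of the potential and the wave speed}

Let $\supp(q_j) \subset B_\rho$ for $j = 1,2$, and fix $x_0 \in \Src$. For large $s$, the open set $\Rec' = x_0 + (1+s)(\Rec - x_0)$ lies outside $\bar{B_\rho}$, after shrinking $\Rec$ if necessary. Proposition \ref{prop_ray} shows that (\ref{data_kernel}) holds on $\Src \times \Rec'$ with a constant $\beta$. We apply the proposition again with the roles of the two sets interchanged. As $\beta$ is constant, we obtain a nonempty open set $\Src' \subset \Gamma \setminus \bar{B_\rho}$ such that $\lambda_1 = \lambda_2$ on $\Src' \times \Rec'$.

For $|x|, |y| > \rho$, the function $G_1 - G_2$ is a smooth solution of the Helmholtz equation in each variable. Unique continuation in $x$ and then in $y$ gives
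\begin{align}
\label{exterior}
G_1(x,y) = G_2(x,y), \quad |x|, |y| > \rho.
\end{align}
Let $P_1 u_1 = 0$ in $B_{2\rho}$, and let $\chi \in C_0^\infty(B_{2\rho})$ be radial and equal to one near $\bar{B_\rho}$. Then $\chi u_1 = \G_1 f$, where $f = -[\Delta,\chi] u_1$ is supported outside $\bar{B_\rho}$. By (\ref{exterior}), the function $\tilde u = \G_2 f + (1 - \chi) u_1$ satisfies
\begin{align}
\label{partner}
P_2 \tilde u = 0 \quad \text{in $B_{2\rho}$}, \qquad \tilde u = u_1 \quad \text{in $B_{2\rho} \setminus B_\rho$}.
\end{align}
We have reduced the problem to one with local data.

Let $n = 2$. We take a smooth bounded domain $\Omega \subset \{x_2 > 0\}$ containing the upper half of $B_{2\rho}$. By (\ref{partner}) and symmetry, the solutions in $\Omega$ that vanish on $\p \Omega \cap \Gamma$ have the same Cauchy data on $\p \Omega \setminus \Gamma$ for the two potentials. The main theorem of \cite{IUY10} says that such data, on any nonempty open part of the boundary of a smooth planar domain, determine a smooth potential. Hence $q_1 = q_2$.

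For $n \ge 3$ we recall Isakov's reflection argument \cite{Is}. If $P_2 u_2 = 0$ in $B_{2\rho}$, then (\ref{partner}) gives
\begin{align*}
\int (q_1 - q_2) u_1 u_2\, dx = \int u_2 P_2(u_1 - \tilde u)\, dx = 0.
\end{align*}
Let $\xi = (\xi',\xi_n) \in \R^n$ with $\xi' \ne 0$. We choose unit vectors $\theta \in \Gamma$ and $\omega$ in the span of $(\xi',0)$ and the $x_n$-axis, both orthogonal to $\xi$, and set
\begin{align*}
\zeta_{1}, \zeta_2 = i\xi/2 \pm \big( (t^2 + |\xi|^2/4)^{1/2} \theta + i t \omega \big).
\end{align*}
Then $\zeta_j \cdot \zeta_j = 0$. By \cite{SU}, $P_j$ annihilates a function $e^{\zeta_j \cdot x}(1 + o(1))$, where the error tends to zero in $L^2(B_{2\rho})$ as $t \to \infty$. Let $u_j$ be its odd part. The product $u_1 u_2$ contains exponentials with the frequencies $(\xi', \pm \xi_n)$ and $(\xi', \pm 2t \omega_n)$, and $\omega_n \ne 0$. Letting $t \to \infty$, we see that the Fourier transform of the even function $q_1 - q_2$ vanishes at $-\xi$. This proves Theorem \ref{thm_potential}.

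To prove Theorem \ref{thm_speed}, we may assume that $\Src$ and $\Rec$ are disjoint. For the equation $\p_t^2 u = c^2 \Delta u$ we apply Theorem \ref{thm_potential} with $q = k^2(1 - c^{-2})$. For $g = c^{-2} dx^2$ let $\kappa = c^{1-n/2}$. Then $(\Delta_g + k^2) u = 0$ if and only if
\begin{align*}
(\Delta + k^2 - q)(\kappa u) = 0, \quad q = \kappa^{-1} \Delta \kappa + k^2 (1 - c^{-2}).
\end{align*}
On $\Rec$ we have $u = 0$, and so $\p_\nu u = c \kappa^{-1} \p_n (\kappa u)$ for the interior normal. Hence Theorem \ref{thm_potential} applies for every $k > 0$, with $\alpha = \kappa_2/\kappa_1$ and $\beta = c_2 \kappa_1 / (c_1 \kappa_2)$. Two different values of $k$ give $c_1 = c_2$. This proves Theorem \ref{thm_speed}.

\section{Necessity of the assumptions at infinity}
\label{sec_examples}

The following examples serve only to delimit the theorems. Like the counterexamples in \cite{DKN, Y}, they rest on separation of variables.

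Let $V_1$ be a smooth function on $\R$ with a positive lower bound, let $V_2(t) = V_1(-t)$, and suppose that $V_1 = V_2$ for $|t| \ge 1$. The Green function of $-\p_t^2 + V_j$ for $t < t'$ is $\phi^j_-(t) \phi^j_+(t')$ divided by the Wronskian, where $\phi^j_\pm$ is the solution decaying at $\pm \infty$. We may normalize these so that $\phi^1_\pm = \phi^2_\pm$ for $\pm t \ge 1$ and $\phi^2_\pm(t) = \phi^1_\mp(-t)$. Then the Wronskians are equal, and the two Green functions agree for $t < -1$ and $t' > 1$.

Let $b \in C_0^\infty(-1,1)$ be non-negative and not even. In the first two examples we use the imaginary frequencies $k = i\sigma$, $\sigma > 0$, which determine the hyperbolic data.

\begin{itemize}
\item[(a)] Let $a > 0$ be smooth, even and equal to $e^{2|t|}$ for $|t| \ge 1$. The two metrics $(a(t) + b(\pm t))(dt^2 + d\theta^2)$ on $\R \times S^1$ have two Euclidean ends. Expanding in Fourier series, we see that they have the same data for $\Src \subset \{t < -1\}$ and $\Rec \subset \{t > 1\}$. They are isometric by a reflection, but no isometry is the identity on $\Src$, since it would be conformal and hence the identity everywhere.

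\item[(b)] The two speeds $c = 1 + b(\pm x_1)$ in the half-space give the same data for $\p_t^2 u = c^2 \Delta u$ when $\Src \subset \{x_1 < -1\}$ and $\Rec \subset \{x_1 > 1\}$. Here we use odd reflection and the Fourier transform in $x_2,\dots,x_n$.

\item[(c)] At $k = 0$, the two compactly supported potentials $|x|^{-2} b(\pm \log|x|)$ give the same data for decaying solutions when $\Src \subset \{|x| < e^{-1}\}$ and $\Rec \subset \{|x| > e\}$. Here we use spherical harmonics and $t = \log|x|$.
\end{itemize}

\end{document}
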